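# Log canonical singularities are perfectoid pure at almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $F$-pure thresholds of the reductions of a complex singularity converge to its log canonical threshold, but whether they ever reach it is an open arithmetic problem. We prove that in mixed characteristic the comparison is exact. If a triple of relative dimension $n$ has a log resolution over $W(k)$ and $p\ge n+2$, then its test ideals equal its multiplier ideals for all exponents. We also prove that log canonical singularities are perfectoid pure, and Du Bois singularities are perfectoid injective, at all but finitely many primes. No ordinarity hypothesis is used. Finally, we show that lim-perfectoid purity does not imply perfectoid purity.

## 1. Introduction

### Previous results

Let $0\ne f\in\mathbb Z[x_1,\dots,x_n]$ vanish at the origin. By Hara and Yoshida [HY], $\operatorname{fpt}_0(f\bmod p)\to\operatorname{lct}_0(f)$ as $p\to\infty$. Bhatt, Hernández, Miller and Mustață [BHMM] showed that every limit of $F$-pure thresholds on smooth $n$-folds, as $p\to\infty$, is a log canonical threshold.

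The question behind these results is whether the limit is attained, and more generally whether Frobenius detects log canonical and Du Bois singularities. Supersingular elliptic curves show that this can fail at infinitely many primes. That it holds at infinitely many primes would follow from the weak ordinarity conjecture [MuS, Tak, BST], which is open.

In mixed characteristic one keeps the ring $R=\mathbb Z_p[[x_1,\dots,x_n]]$ and replaces Frobenius by perfectoid algebras. The perfectoid pure (or plus-pure) threshold is
$$\operatorname{ppt}_p(f)=\sup\{t\in\mathbb Q_{\ge0}: f^t\notin\mathfrak mR^+\},$$
where $R^+$ is the absolute integral closure. A local ring $(R,\mathfrak m)$ is *perfectoid pure* if it has a pure map to a perfectoid ring. It is *perfectoid injective* if some map to a perfectoid ring is injective on all $H^i_{\mathfrak m}$ [B2]. There is also a test ideal $\tau$ [MS, B1].

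The known general comparisons go in one direction.

* One has $\tau\subseteq\mathcal J$, with equality after inverting $p$ [B1], and $\operatorname{ppt}\le\operatorname{lct}$ [C+].
* Perfectoid pure normal $\mathbb Q$-Gorenstein rings are log canonical, and perfectoid injective singularities are Du Bois after inverting $p$ [B2, C+].

In the other direction, restriction to the special fibre and [HY] handle one exponent $t$ at a time, for $p$ larger than a bound depending on $t$. This gives only $\operatorname{ppt}_p(f)\to\operatorname{lct}_0(f)$. Exact results are known for special classes, including lifts of quasi-$F$-split complete intersections [Yo] and certain diagonal hypersurfaces [Ya]. A mixed characteristic counterpart of weak ordinarity for Calabi–Yau varieties is proposed in [PS] and proved there for hypersurfaces.

### New results

Let $k$ be a perfect field of characteristic $p$ and $W=W(k)$. A *triple* $(X,\Delta,\mathfrak a)$ consists of a normal integral flat $W$-scheme of finite type, a $\mathbb Q$-divisor $\Delta\ge0$ with $K_X+\Delta$ $\mathbb Q$-Cartier, and a nonzero ideal.

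A *log resolution over $W$* is a blow-up $\pi:Y\to X$ of a nonzero ideal $\mathfrak b$ with the following properties. The scheme $Y$ is smooth over $W$, and $\mathfrak a\mathcal O_Y=\mathcal O_Y(-F)$, $\mathfrak b\mathcal O_Y=\mathcal O_Y(-F_{\mathfrak b})$. The divisors $F$, $F_{\mathfrak b}$ and $\pi_*^{-1}\Delta$ are supported on a divisor $E$ with simple normal crossings relative to $W$. We put
$$\mathcal J(X,\Delta,\mathfrak a^t)=\pi_*\mathcal O_Y(\lceil K_Y-\pi^*(K_X+\Delta)-tF\rceil),$$
and we write $\tau(X,\Delta,\mathfrak a^t)$ for the test ideal of [B1], recalled in §5.

**Theorem A.** *Let $(X,\Delta,\mathfrak a)$ be a triple of relative dimension $n\geq1$ with a log resolution over $W$. If $p\ge n+2$, then*
$$\tau(X,\Delta,\mathfrak a^t)=\mathcal J(X,\Delta,\mathfrak a^t)\qquad\text{for all }t\in\mathbb Q_{\ge0}.$$
*Moreover, $\tau(X,\Delta+s\operatorname{div}(p),\mathfrak a^t)$ is the same ideal for all rational $0\le s<1-\frac n{p-1}$.*

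A log resolution in characteristic zero spreads out. So Theorem A applies to a model of any characteristic zero triple at all but finitely many primes, for all exponents at once.

**Corollary.** *If $0\neq f\in\mathbb Z[x_1,\dots,x_n]$ and $f(0)=0$, then $\operatorname{ppt}_p(f)=\operatorname{lct}_0(f)$ for all but finitely many $p$.*

**Theorem B.** *Let $A$ be a finitely generated domain of characteristic zero, and let $X$ be an $A$-scheme of finite type whose generic fibre is Du Bois (respectively, log canonical). There is $0\ne a\in A$ with the following property. For every perfect field $k$ of positive characteristic and every homomorphism $A[1/a]\to W(k)$, the local rings of $X_{W(k)}$ at the closed points of its special fibre are perfectoid injective (respectively, perfectoid pure).*

Together with the converses in [B2, Theorem C], this characterizes both classes. For $X$ of finite type over $\mathbb Z$, the fibre $X_{\mathbb Q}$ is Du Bois if and only if $X$ is perfectoid injective at all large primes. If $X_{\mathbb Q}$ is normal and $\mathbb Q$-Gorenstein, it is log canonical if and only if $X$ is perfectoid pure at all large primes.

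A ring $S$ is *lim-perfectoid pure* if $S\to S_{\rm perfd}$ is pure, where $S_{\rm perfd}$ is the derived limit of all perfectoid $S$-algebras. The authors of [B2] expected this to be equivalent to perfectoid purity. Part (3) below shows that it is not.

**Theorem C.** *Let $Y$ be smooth and projective over $W$, with geometrically connected fibres of dimension $m\ge1$, and let $p\ge m+3$. Let $L$ be ample and $S=\bigoplus_{j\ge0}H^0(Y,L^j)$.*

1. *If $\omega_{Y/W}$ is trivial, the local ring of $S$ at $(p,S_{>0})$ is perfectoid pure.*
2. *If $L=\omega_{Y/W}^{-1}$, the test ideal of $S$ is trivial; that is, $S$ is BCM-regular.*
3. *If $Y$ is a curve of genus at least $2$ and $L=\omega_{Y/W}^2$, the $p$-adic completion of $S$ is lim-perfectoid pure but not perfectoid pure.*

These theorems concern the schemes over $W$. They do not settle the weak ordinarity conjecture, which concerns the special fibres.

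### Method

The main tool (§3) is a natural retraction of perfectoid cohomology onto coherent cohomology, up to a constant of valuation just over $n/(p-1)$. A constant of valuation less than $1$ cannot kill a class defined over $W$, so this loss disappears on descending to $W$.

The retraction applies the antisymmetrization of Deligne and Illusie [DI] to the complexes of [BMS]. Related Hodge–Tate decompositions appear in [Min] and [BL].

We must then pass from perfectoid cohomology, which is a complex, to actual perfectoid rings. Theorem C(3) shows that this is not formal. For Theorem A we use a test element argument (§4) modelled on [CLMST]. For Theorem B we globalize, in the spirit of [MuS, BST], and use Artin vanishing on a general double cover (§6).

## 2. Preliminaries

Let $C$ be a completed algebraic closure of $W[1/p]$, with valuation ring $\mathcal O_C$, maximal ideal $\mathfrak m_C$ and $v(p)=1$. A module is *almost zero* if $\mathfrak m_C$ kills it, and $\approx$ denotes an almost isomorphism. Local cohomology at an ideal containing $p$ is $p$-power torsion and is unchanged by derived $p$-completion.

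If $c\in\mathcal O_C$ and $v(c)<1$, then $\mathcal O_C/Wc$ is torsion-free. Since $W$ is complete, it follows that
$$W\to\mathcal O_C,\quad 1\mapsto c,\quad\text{is a split injection of $W$-modules.}\tag{1}$$

Perfectoid rings are reduced. We use the following facts from [BS, 7.4, 8.12, 8.13, 10.11].

**(P1)** An integral algebra $S$ over a perfectoid ring $Q$ has a universal map to a perfectoid ring $S_{\rm perfd}$. If $Q\to S$ is surjective, so is $Q\to S_{\rm perfd}$. The construction commutes with $p$-completed filtered colimits and with $p$-completed derived base change along maps of perfectoid rings.

**(P2)** For $h\in Q$, put $(h)_{\rm perfd}=\ker(Q\to(Q/h)_{\rm perfd})$. If a map $S\to S'$ of finite $Q$-algebras is an isomorphism after inverting $h$, then the cone of $S_{\rm perfd}\to S'_{\rm perfd}$ is a complex of $Q/(h)_{\rm perfd}$-modules.

For $X$ of finite type over $W$, let $X_C^{\rm rig}$ be the generic fibre of the $p$-adic completion of $X\otimes\mathcal O_C$. Put
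$$\mathcal P(X)=R\Gamma_v(X_C^{\rm rig},\mathcal O^+),\qquad \mathcal P(S)=\mathcal P(\operatorname{Spec}S).$$
This is contravariant, satisfies Zariski descent, and receives a map from $R\Gamma(X,\mathcal O)\otimes\mathcal O_C$. The higher cohomology of $\mathcal O^+$ on affinoid perfectoids is almost zero [S2, 8.8]. Hence $\mathcal P$ almost agrees with the pro-étale cohomology of $\widehat{\mathcal O}^+$.

For $X$ proper and possibly singular, the primitive comparison theorem [S1, 3.13, 3.17] gives, naturally in $X$,
$$H^i_{(p)}(\mathcal P(X))\approx H^{i-1}_{\text{ét}}(X_C,\mathbb Q_p/\mathbb Z_p)\otimes_{\mathbb Z_p}\mathcal O_C.\tag{2}$$

**Lemma 2.1.** *Let $W[t_1^{\pm1},\dots,t_N^{\pm1}]\to S$ be surjective. Let $S_e$ be obtained by formally adjoining $p^e$-th roots of all the $t_j$. Put $T=(\varinjlim S_e\otimes\mathcal O_C)_{\rm perfd}$ and $\Gamma=\mathbb Z_p(1)^N$. For every ideal $\mathfrak m\ni p$ of $S$,*
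$$R\Gamma_{\mathfrak m}\mathcal P(S)\approx R\Gamma(\Gamma,R\Gamma_{\mathfrak m}T),\qquad \varinjlim_e H^i_{\mathfrak m}(\mathcal P(S_e))\approx H^i_{\mathfrak m}(T).$$

*Proof.* A point of the generic fibre of $S$ with values in an affinoid perfectoid $(D,D^+)$ over $C$ is a $W$-algebra map $S\to D^+$. Since $D^+$ is perfectoid, extending this map to $T$ amounts to choosing compatible $p$-power roots of the $t_j$. Thus the generic fibre of $T$ is an affinoid perfectoid $p^e\Gamma$-torsor over that of $S_e$. Descent gives $\mathcal P(S_e)\approx R\Gamma(p^e\Gamma,T)$.

This group cohomology is computed by a finite Koszul complex, so it commutes with $R\Gamma_{\mathfrak m}$. By (P1), $T/p^m$ is a discrete $\Gamma$-module. On discrete modules, $\varinjlim_eR\Gamma(p^e\Gamma,-)$ is the identity. ∎

## 3. A natural retraction

**Proposition 3.1.** *Let $p\ge n+2$, and fix $c\in\mathcal O_C$ with $v(c)>n/(p-1)$. Let $X$ be of finite type over $W$. Let $Y\to X$ be a morphism from a smooth finite type scheme or Deligne–Mumford stack over $W$ of relative dimension at most $n$. There is a $\Gamma(X,\mathcal O)\otimes\mathcal O_C$-linear map*
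$$\rho:\mathcal P(X)\to R\Gamma(Y,\mathcal O)\,\widehat\otimes_W\,\mathcal O_C$$
*whose restriction to $R\Gamma(X,\mathcal O)$ is $c$ times pullback. These maps are natural in $Y$ and pass to homotopy limits of diagrams of such $Y$.*

*Proof.* Let $\mathcal C$ be the category of affine $W$-schemes admitting an étale map to some $\mathbb G_m^r$ with $r\le n$, and all $W$-morphisms between them. We work in the derived category of presheaves of modules over $O:U\mapsto\Gamma(U,\mathcal O)\widehat\otimes\mathcal O_C$ on $\mathcal C$. This builds in the required naturality.

Put $\varpi=\zeta_p-1$, so that $v(\varpi)=1/(p-1)$. Define
$$K(U)=R\Gamma_{\text{proét}}(U_C^{\rm rig},\widehat{\mathcal O}^+),\qquad\widetilde\Omega=L\eta_\varpi K,\qquad\Omega^i(U)=\Omega^i_{U/W}\widehat\otimes\mathcal O_C .$$
The functor $L\eta$ is defined on any ringed topos, is lax symmetric monoidal, and here is computed objectwise [BMS, §6]. We trivialize the Breuil–Kisin twist $\mathcal O_C\{1\}$. By [BMS, §8, especially 8.3, 8.13 and 8.15]:

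* $H^0K=H^0\widetilde\Omega=O$, and $H^iK$ is almost zero for $i>n$.
* Cup product gives $\bigwedge^iH^1\widetilde\Omega\cong H^i\widetilde\Omega$.
* Functoriality of cotangent complexes gives a natural map $\widehat L_{O(U)/W}[-1]\to K(U)$. On $H^1$ it identifies $\Omega^1$ with $\varpi H^1K\cong H^1\widetilde\Omega$.

Precompose the last map with $\Omega^1_{U/W}=L_{U/W}\to\widehat L_{O(U)/W}$. This uses the fact that $U$ is defined over $W$, and gives a map $\Omega^1[-1]\to\tau^{\le1}K$.

The cone of $\tau^{\le1}\widetilde\Omega\to\tau^{\le1}K$ is $(H^1K/\varpi)[-1]$. The induced map from $\Omega^1[-1]$ to this cone is a map of presheaves placed in the same degree, and it vanishes objectwise. So our map lifts to a map $\sigma:\Omega^1[-1]\to\widetilde\Omega$ that is an isomorphism on $H^1$.

For $i\le n$, the integer $i!$ is invertible, so antisymmetrization gives a section $\Omega^i\to(\Omega^1)^{\otimes i}$. Composing with $\sigma^{\otimes i}$ and multiplication gives a map $\Omega^i[-i]\to\widetilde\Omega$ that is an isomorphism on $H^i$. Therefore
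$$\bigoplus_{i=0}^n\Omega^i[-i]\cong\widetilde\Omega,$$
and $O\to\widetilde\Omega$ has a retraction.

By [BMS, Lemma 6.9], there is a map $\tau^{\le n}K\to\widetilde\Omega$ that is multiplication by $\varpi^n$ on $H^0$. Write $c=\varepsilon\varpi^n$ with $\varepsilon\in\mathfrak m_C$. Since $\tau^{\le n}K\to\mathcal P$ is an almost isomorphism, we can form
$$\mathcal P\xrightarrow{\ \varepsilon\otimes-\ }\mathfrak m_C\otimes\mathcal P\cong\mathfrak m_C\otimes\tau^{\le n}K\to\tau^{\le n}K\to\widetilde\Omega\to O.$$
Its restriction to $O$ is multiplication by $c$.

Finally, take homotopy limits over all $U\to Y$ with $U\in\mathcal C$. Such $U$ form a basis for the étale topology, and $O/p^m$ has no higher cohomology on them. We obtain
$$\mathcal P(X)\to R\lim\mathcal P(U)\to R\lim O(U)=R\Gamma(Y,\mathcal O)\widehat\otimes\mathcal O_C.\qquad∎$$

## 4. From big Cohen–Macaulay algebras to $\mathcal P$

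We abbreviate "balanced big Cohen–Macaulay" to BCM. For a complete local domain $R$ of mixed characteristic, any set of perfectoid BCM $R^+$-algebras maps $R^+$-linearly to a common one [MS, Theorem 4.9].

**Proposition 4.1.** *Let $S$ be a normal domain, flat and of finite type over $W$. Let $\mathfrak m\ni p$ be a maximal ideal of height $d=n+1$, and put $R=\widehat{S_{\mathfrak m}}$. Let $u\in S$ be such that $S[1/pu]$ is regular.*

*Suppose that $\eta\in H^d_{\mathfrak m}(S)$ and $s\in\mathbb Q_{\ge0}$ satisfy $p^s\eta=0$ in $H^d_{\mathfrak m}(B)$ for some perfectoid BCM $R^+$-algebra $B$. Then, after inverting an element of $S\smallsetminus\mathfrak m$,*
$$\mathfrak m_C\,p^su^{d+1}\eta=0\quad\text{in }H^d_{\mathfrak m}(\mathcal P(S)).$$

*Proof.* **Step 1: projections.** We find finitely many $n$-tuples $x^{(\alpha)}$ in $\mathfrak m$, and elements $h_\alpha\in pA_\alpha$, where $A_\alpha=W[[x^{(\alpha)}]]$, such that:

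* $R$ is finite over $A_\alpha$, and étale over it after inverting $h_\alpha$;
* $pu$ lies in the radical of $\sum_\alpha h_\alpha R$.

Choose algebra generators $z_1,\dots,z_M$ of $S$ such that $p,z_1,\dots,z_n$ is a system of parameters at $\mathfrak m$. A closed point $y$ of $\operatorname{Spec}R[1/pu]$ has residue field finite over $W[1/p]$. So it gives a smooth geometric point of $\operatorname{Spec}S[1/p]\subset\mathbb A^M$. By Bertini's theorem, a general linear space of codimension $n$ through this point meets $\operatorname{Spec}S[1/p]$ transversally, and only at smooth points.

The tuples $x_i=z_i+p\sum_jw_{ij}z_j$, with $w_{ij}\in W$, are Zariski dense among linear projections. Hence one of them is étale along the whole fibre through $y$. For this tuple, $R$ is finite over $A=W[[x]]$ and is a localization of $S\otimes_{W[x]}A$. So there is $h\in pA$ with $h(y)\ne0$ and $R[1/h]$ étale over $A$. Quasi-compactness of $\operatorname{Spec}R[1/pu]$ finishes this step.

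**Step 2: a tower.** After localizing $S$, choose a presentation as in Lemma 2.1 in which the list $t_j$ includes all the $1+x_i^{(\alpha)}$. Let $T$ be as in that lemma. Let $T'$ be obtained in the same way with $R$ in place of $S$.

Let $V$ be the completion of $W[t^{\pm1}]$ at the preimage of $\mathfrak m$. The $t_j$ form a $p$-basis of $V/p$, so adjoining $\mathcal O_C$ and their $p$-power roots to $V$ gives a ring with perfectoid $p$-completion. By (P1), $T'=T\widehat\otimes^L_{W[t^{\pm1}]}V$. Hence $H^i_{\mathfrak m}(T')=H^i_{\mathfrak m}(T)$.

We claim that
$$\mathfrak m_Cu\,H^i_{\mathfrak m}(T)=0\ \ (i<d),\qquad \mathfrak m_Cu\,p^s\eta=0\ \text{ in }H^d_{\mathfrak m}(T).\tag{3}$$

**Step 3: proof of (3).** Fix $\alpha$ and omit it from the notation. Note that $R^+=A^+$.

Each of the finitely many $A$-embeddings $\sigma:R\to R^+$ extends to an automorphism $\tilde\sigma$ of $R^+$. The class $p^s\sigma(\eta)$ dies in the twist of $B$ by $\tilde\sigma^{-1}$. Replace $B$ by a perfectoid BCM $A^+$-algebra receiving all these twists. Then $p^s\sigma(\eta)=0$ in $H^d_{\mathfrak m}(B)$ for every $\sigma$.

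Let $Q$ be the $p$-completion of $(A\otimes_W\mathcal O_C)[(1+x_i)^{1/p^\infty}]$. It is perfectoid, and it is the completed union of regular local rings finite over $A$. Embed this union in $R^+$. Since $B$ is faithfully flat over each of these regular rings, $Q\to B$ is $p$-completely faithfully flat.

Let $R_e$ be obtained from $R$ by adjoining $p^e$-th roots of the remaining $t_j$, and put $T_e=(R_e\otimes_AQ)_{\rm perfd}$. Then $T'$ is the completed colimit of the $T_e$. The finite étale $A[1/h]$-algebra $R_e[1/h]$ splits over $R^+[1/h]$. So
$$R_e\otimes_AB\to\prod_{\operatorname{Hom}_{A\text{-alg}}(R_e,R^+)}B$$
is an isomorphism after inverting $h$.

By (P1) and (P2), the cone of $T_e\widehat\otimes^L_QB\to\prod B$ is a complex of $Q/(h)_{\rm perfd}$-modules. Take local cohomology at $(p,x)$ and use faithful flatness. We find that $(h)_{\rm perfd}$ kills the kernel of
$$H^i_{\mathfrak m}(T_e)\to\prod H^i_{\mathfrak m}(B).$$
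For $i<d$ the target is zero. For $i=d$ the kernel contains $p^s\eta$.

Passing to the colimit, every $(h_\alpha)_{\rm perfd}$ kills $p^s\eta\in H^d_{\mathfrak m}(T')$ and all of $H^i_{\mathfrak m}(T')$ for $i<d$. Let $I$ be the kernel of $T'\to(T'/\sum h_\alpha T')_{\rm perfd}$. By (P1), $I$ agrees with $\sum(h_\alpha)_{\rm perfd}T'$ modulo every power of $p$. So $I$ kills the same classes. The ideal $I$ is radical, so it contains $pu$, and hence $\mathfrak m_Cu$. This proves (3).

**Step 4: descent.** The group $\Gamma$ acts $S\otimes\mathcal O_C$-linearly. Consider the spectral sequence
$$H^a(\Gamma,H^b_{\mathfrak m}(T))\Rightarrow H^{a+b}R\Gamma(\Gamma,R\Gamma_{\mathfrak m}T)\approx H^{a+b}_{\mathfrak m}(\mathcal P(S)).$$
The kernel of the edge map to $H^d_{\mathfrak m}(T)$ is filtered by $d$ subquotients of terms with $b<d$. By (3), each is killed by $\mathfrak m_Cu$. Also by (3), this kernel contains $\mathfrak m_Cu\,p^s\eta$. Since $\mathfrak m_C^2=\mathfrak m_C$, the proposition follows. ∎

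## 5. Proof of Theorem A

The test ideal of [B1] is
$$\tau(X,\Delta,\mathfrak a^t)=\operatorname{Tr}\,g_*\mathcal O_{X'}\big(K_{X'}-g^*(K_X+\Delta+\epsilon G)-tF'\big).$$
Here $G$ is a sufficiently large Cartier divisor, $0<\epsilon\ll1$, and $g:X'\to X$ is a sufficiently large alteration with $\mathfrak a\mathcal O_{X'}=\mathcal O(-F')$. It follows that $\tau\subseteq\mathcal J$, that $\tau$ decreases as $\Delta$ increases, and that
$$\tau\big(X,\Delta+\tfrac tq\operatorname{div}(a)\big)\subseteq\tau(X,\Delta,\mathfrak a^t)\qquad(0\neq a\in\mathfrak a^q).\tag{4}$$

We use three properties from [B1, Theorem B]. First, $\tau[1/p]=\mathcal J[1/p]$. Second, $\tau$ commutes with étale base change. Third, $\tau$ agrees on complete local rings with the ideal of [MS], in the following sense.

Let $x$ be a closed point of the special fibre, $R=\widehat{\mathcal O}_{X,x}$ and $d=n+1$. Suppose that $K_X\ge0$ and $K_X+\Delta=\lambda\operatorname{div}(f)$ near $x$. For a sufficiently large perfectoid BCM $R^+$-algebra $B$,
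$$\tau(X,\Delta+s\operatorname{div}(p))R=\operatorname{Ann}_{\omega_R}\{\eta\in H^d_{\mathfrak m}(R):p^sf^\lambda\eta=0\text{ in }H^d_{\mathfrak m}(B)\}.\tag{5}$$

It therefore suffices to prove $\mathcal J(X,\Delta,\mathfrak a^t)\subseteq\tau(X,\Delta+s\operatorname{div}(p),\mathfrak a^t)$ at each such $x$. We may take $X=\operatorname{Spec}S_0$, shrink it around $x$, and extend $k$ finitely.

**Step 1: reduction to one function.** Suppose that a linear system defines an immersion of $Y$ into a projective space over $W$. After a finite extension of $k$, Bertini's theorem gives a member $H$ transversal to all strata of $(Y_k,E_k)$. Since $\pi$ is proper, $E+H$ has relative simple normal crossings after shrinking $X$.

Apply this to elements of $\mathfrak a^q\mathfrak b$. They define an immersion because $Y$ is the blow-up of $\mathfrak b$ and $X$ is affine. We get $a\in\mathfrak a^q$ with $\operatorname{div}_Y(a)=qF+F_{\mathfrak b}+H$. For $q\gg0$, the term $\frac tq(F_{\mathfrak b}+H)$ does not affect the rounding, so
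$$\mathcal J\big(X,\Delta+\tfrac tq\operatorname{div}(a)\big)=\mathcal J(X,\Delta,\mathfrak a^t).$$
By (4), after enlarging $\Delta$ and $E$ we may assume $\mathfrak a=\mathcal O_X$.

Next apply it to $\lfloor\pi^*(K_X+\Delta)\rfloor-\lceil\pi_*^{-1}\Delta\rceil-jF_{\mathfrak b}$, which is very ample for $j\gg0$. After changing $K_X$ by a principal divisor, we obtain
$$\pi^*(K_X+\Delta)=H+\{\pi^*(K_X+\Delta)\}+\lceil\pi_*^{-1}\Delta\rceil+jF_{\mathfrak b}.$$
The fractional part is supported on $E$, and $K_X\ge0$. Shrinking $X$, write $K_X+\Delta=\lambda\operatorname{div}(f)$ with $f\in S_0$ and $\lambda\in\mathbb Q_{>0}$. Then $Z=\operatorname{div}_Y(f)$ has relative simple normal crossings support containing that of $F_{\mathfrak b}$. In particular, $S_0[1/f]$ is smooth over $W$.

**Step 2: a tame cover.** Choose $r\gg0$ prime to $p$, and put $b=\lceil r\lambda\rceil+d+1$. Then $\lfloor\frac brZ\rfloor=\lfloor\lambda Z\rfloor$. Let $S$ be the normalization of $S_0[u]/(u^r-f)$. It is a finite product of normal domains, and $S[1/u]$ is smooth over $W$.

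Take the stack of $r$-th roots of the components of $Z$, and let $\mathcal Y$ be its normalization in the cover $u^r=f$. Locally $f=w\prod y_i^{a_i}$ with $w$ a unit. There $\mathcal Y$ is the quotient stack of $\operatorname{Spec}\mathcal O_Y[w^{1/r},y_i^{1/r}]$ by the subgroup of a power of $\mu_r$ that fixes $u$.

So $\mathcal Y$ is a smooth tame Deligne–Mumford stack over $W$, and it maps to $\operatorname{Spec}S$. The derived pushforward of $\mathcal O_{\mathcal Y}$ to $Y$ is
$$\bigoplus_{i\in\mathbb Z/r}u^i\,\mathcal O_Y(\lfloor\tfrac irZ\rfloor).\tag{6}$$

**Step 3: conclusion.** Let $\eta\in H^d_{\mathfrak m}(R)$ satisfy $p^sf^\lambda\eta=0$ in $H^d_{\mathfrak m}(B)$. For each maximal ideal $\mathfrak n$ of $S$ over $\mathfrak m$, embed $\widehat{S_{\mathfrak n}}$ in $R^+$ over $R$. Then $p^su^{\lceil r\lambda\rceil}\eta=0$ in $H^d_{\mathfrak m}(B)$. By Proposition 4.1, after localizing around $\mathfrak n$,
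$$\mathfrak m_C\,p^su^b\eta=0\quad\text{in }H^d_{\mathfrak n}(\mathcal P(S)).$$

Choose $c$ with $\frac n{p-1}<v(c)<1-s$. Proposition 3.1 gives
$$\mathfrak m_C\,c\,p^su^b\eta=0\quad\text{in }H^d_{\mathfrak n}(R\Gamma(\mathcal Y,\mathcal O))\otimes_W\mathcal O_C.$$
The ideal $\mathfrak m_Ccp^s$ contains an element of valuation less than $1$. By (1), $u^b\eta=0$ in $H^d_{\mathfrak n}(R\Gamma(\mathcal Y,\mathcal O))$.

Summing over $\mathfrak n$ and using (6), we see that $\eta$ lies in the kernel of
$$H^d_{\mathfrak m}(R)\to H^d_{\mathfrak m}\big(R\Gamma(Y,\mathcal O_Y(\lfloor\lambda Z\rfloor))\big).$$
The Matlis dual of this map is the inclusion of $\pi_*\omega_Y(-\lfloor\lambda Z\rfloor)\otimes R=\mathcal J(X,\Delta)R$ in $\omega_R$. So $\mathcal J(X,\Delta)R$ annihilates $\eta$, and (5) proves the theorem. ∎

*Proof of the Corollary.* Spread out a log resolution over some $\mathbb Z[1/N]$. For $p\gg0$, the image of a component of $E$ contains the origin modulo $p$ exactly when it contains the origin in characteristic zero. Thus the log canonical threshold of $f$ on $\mathbb Z_p[[x]]$ is $\operatorname{lct}_0(f)$.

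For $t<\operatorname{lct}_0(f)$, Theorem A shows that $\tau(f^t)$ is trivial there. By (5), $f^t$ does not kill the socle of $H^d_{\mathfrak m}(R)$ in $H^d_{\mathfrak m}(B)$. So $f^t\notin\mathfrak mR^+$, and $\operatorname{ppt}_p(f)\ge\operatorname{lct}_0(f)$. The opposite inequality is [C+, Theorem D]. ∎

## 6. Proof of Theorem B

For singularities that are not log terminal, we cannot afford the factor $u^{d+1}$ in Proposition 4.1. We use a global argument instead.

Let $X\subset\mathbb P=\mathbb P^N$ be a closed subscheme and $\theta$ a form of degree $2\ell$. Let $X'\to X$ be the double cover $z^2=\theta$. Given homogeneous coordinates, let $f_e:\mathbb P\to\mathbb P$ raise them to the $p^e$-th power. Put $X'_e=X'\times_{\mathbb P,f_e}\mathbb P$. A superscript $-$ denotes the part anti-invariant under $z\mapsto-z$.

**Lemma 6.1.** *Over $\mathbb C$, let $p$ be odd, and let $\theta$ and the coordinates be general. Then*
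$$H^j(X',\mathbb Z/p^m)^-\to H^j(X'_e,\mathbb Z/p^m)^-$$
*is injective for all $j,e,m$.*

*Proof.* Put $\Lambda=\mathbb Z/p^m$. Fix a Whitney stratification $\mathcal S$ of $\mathbb P$, with connected strata, for which $X$ is a union of strata. By generality, $H=V(\theta)$ is smooth, and $H$ and all coordinate linear subspaces are transversal to $\mathcal S$.

Let $j:U=\mathbb P\smallsetminus H\to\mathbb P$ be the inclusion, and let $\mathcal L$ be the sign local system of the double cover on $U$. Define
$$\Phi(G)=R\Gamma_c(U,G\otimes\mathcal L).$$
The map in the lemma is induced by applying $\Phi$ to $\Lambda_X\to f_*f^*\Lambda_X$, where $f=f_e$.

Since $U$ is affine, $\Phi$ is left exact for the perverse $t$-structure [BBD, 4.1]. Hence, for every constructible complex $G$, there are natural maps
$$H^i\Phi(G)\to H^0\Phi({}^{\mathfrak p}\mathcal H^iG).\tag{7}$$

Suppose that $G$ is $\mathcal S$-constructible. By transversality, the stalk of $Rj_*(G\otimes\mathcal L)$ at $y\in H$ is the cohomology of a punctured disc with coefficients in $G_y\otimes\mathcal L$. It vanishes, because the monodromy is $-1$ and $2$ is invertible. So $\Phi(G)=R\Gamma(U,G\otimes\mathcal L)$. Artin vanishing now shows that $\Phi$ is $t$-exact on $\mathcal S$-constructible complexes. In particular, (7) is bijective for $G=\Lambda_X$.

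The image of $df$ at any point is the tangent space of a coordinate linear subspace. Thus $f$ is transversal to $\mathcal S$, and $f^*\cong f^!$ on $\mathcal S$-constructible complexes [KS, 5.4.13]. Since $f$ is finite, $f_*f^*$ is $t$-exact on these complexes.

Let $P$ be an $\mathcal S$-constructible perverse sheaf. The kernel of $P\to f_*f^*P$ is a perverse subsheaf of $P$, so it is $\mathcal S$-constructible. It vanishes on the torus, where $f$ is a covering map. Every stratum meets the torus, so the kernel is zero.

Apply this to $P={}^{\mathfrak p}\mathcal H^i\Lambda_X$. Left exactness of $\Phi$ shows that
$$H^0\Phi({}^{\mathfrak p}\mathcal H^i\Lambda_X)\to H^0\Phi({}^{\mathfrak p}\mathcal H^if_*f^*\Lambda_X)$$
is injective. Naturality of (7) finishes the proof. ∎

**Proposition 6.2.** *Let $k$ be algebraically closed, $n\ge1$ and $p\ge n+2$. Let $X\subset\mathbb P=\mathbb P^N_W$ be a flat closed subscheme, and let $x\in X$ be a closed point. Let $\epsilon_a:Y_a\to X$ be a diagram, indexed by a finite poset, of smooth projective $W$-schemes of relative dimension at most $n$. Put*
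$$D=R\lim_aR\epsilon_{a*}\mathcal O_{Y_a},\qquad M=R\mathcal Hom_{\mathbb P}(D,\omega_{\mathbb P/W}[N]).$$
*Suppose that for some $\ell\ge1$ and some form $\theta$ of degree $2\ell$:*

1. *$\mathcal O_X\to D$ is an isomorphism near $x$;*
2. *$H^j(\mathbb P,M(\ell))$ generates the sheaf $\mathcal H^j(M(\ell))$ for every $j$;*
3. *$\theta(x)\ne0$, and $\theta$ cuts out a $W$-smooth divisor, possibly empty, on each $Y_a$.*

*Then $\mathcal O_{X,x}$ is perfectoid injective.*

*Proof.* **Choices.** By properness, hypothesis 3 depends only on $\theta\bmod p$. Choose coordinates such that $x$ lies in the torus. The scheme $X_C$ is defined over a countable subfield of $C$. Perturb $\theta$ and the coordinates by multiples of $p$ so that their coefficients are algebraically independent over this subfield. After a suitable embedding of the resulting field of definition in $\mathbb C$, Lemma 6.1 applies.

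Taking the colimit over $m$ and using (2), we find that
$$H^i_{(p)}(\mathcal P(X'))^-\to H^i_{(p)}(\mathcal P(X'_e))^-\quad\text{is almost injective.}\tag{8}$$

Let $\operatorname{Spec}S$ be the intersection of $X$ with the torus, and let $\mathfrak m$ be the ideal of $x$. Let $S_e$ and $T$ be as in Lemma 2.1. The $p$-completed localization of $T$ at $\mathfrak m$ is a perfectoid $\mathcal O_{X,x}$-algebra with the same local cohomology as $T$. So it suffices to show that $H^i_{\mathfrak m}(S)\to H^i_{\mathfrak m}(T)$ is injective. If it is not, its kernel contains some $\eta\neq0$ with $\mathfrak m\eta=0$.

**A nonzero global class.** Trivialize $\mathcal O(-\ell)$ on the torus and view $\eta$ as a class in $H^i_x(\mathcal O_X(-\ell))$. Enlarging supports to the special fibre gives
$$\bar\eta\in H^i_{(p)}R\Gamma(X,\mathcal O(-\ell))=H^i_{(p)}R\Gamma(X',\mathcal O)^-.$$

By local and global duality, the $\operatorname{Hom}_W(-,W[1/p]/W)$-dual of
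$$H^i_x(D(-\ell))\to H^i_{(p)}R\Gamma(\mathbb P,D(-\ell))\tag{9}$$
is the restriction map $H^{1-i}(\mathbb P,M(\ell))\to\mathcal H^{1-i}(M(\ell))^\wedge_x$. By hypothesis 2, this map is surjective modulo $\mathfrak m$. So (9) is injective on elements killed by $\mathfrak m$. By hypothesis 1, the image of $\bar\eta$ in $H^i_{(p)}R\Gamma(\mathbb P,D(-\ell))$ is nonzero.

**The same class vanishes.** Let $\varepsilon\in\mathfrak m_C$. By Lemma 2.1, $\varepsilon\eta$ dies in $H^i_{\mathfrak m}(\mathcal P(S_e))$ for some $e$.

There is a map $H^i_{\mathfrak m}(\mathcal P(S_e))\to H^i_{(p)}(\mathcal P(X'_e))^-$ defined as follows. Pull back to the double cover, multiply by the chosen generator of $\mathcal O(-\ell)\subset\mathcal O_{X'}$, and forget supports for the Zariski sheaf $\mathcal P\otimes^L(\mathbb Q_p/\mathbb Z_p)[-1]$. This map sends the image of $\eta$ to the image of $\bar\eta$. So $\varepsilon\bar\eta$ dies in $H^i_{(p)}(\mathcal P(X'_e))$. Since $\varepsilon$ was arbitrary, (8) gives
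$$\mathfrak m_C\bar\eta=0\quad\text{in }H^i_{(p)}(\mathcal P(X')).$$

By hypothesis 3, the schemes $Y'_a=Y_a\times_XX'$ are smooth over $W$. Choose $c$ with $\frac n{p-1}<v(c)<1$. Proposition 3.1 gives
$$\rho:\mathcal P(X')\to R\lim_aR\Gamma(Y'_a,\mathcal O)\otimes\mathcal O_C=R\Gamma(\mathbb P,D\oplus D(-\ell))\otimes\mathcal O_C.$$
Hence $\mathfrak m_Cc\,\bar\eta=0$ in $H^i_{(p)}R\Gamma(\mathbb P,D(-\ell))\otimes\mathcal O_C$. By (1), the image of $\bar\eta$ in $H^i_{(p)}R\Gamma(\mathbb P,D(-\ell))$ is zero. This is a contradiction. ∎

*Proof of Theorem B.* Let $F=\operatorname{Frac}A$, and suppose first that $X_F$ is Du Bois. We may assume that $X$ is affine and is open in a closed subscheme $\overline X\subset\mathbb P^N_A$ with reduced generic fibre.

Choose a cubical hyperresolution of $\overline X_F$ [GNPP]. This is a finite diagram of smooth projective schemes $Y_a$, of dimension at most some $n\ge1$, whose complex $D$ is the Du Bois complex $\underline\Omega^0_{\overline X_F}$. By Serre's theorems, hypothesis 2 of Proposition 6.2 holds over $F$ for some $\ell$. By Bertini's theorem in characteristic zero, there are forms $\theta_0,\dots,\theta_N$ of degree $2\ell$, with no common zero, each cutting out a smooth divisor on every $Y_a$.

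After inverting an element of $A$, all these data and properties extend over $A$, including the isomorphism $\mathcal O_X\cong D|_X$. We may also assume that $A$ is regular, that $(n+1)!$ is invertible in $A$, and that $\overline X$ and all the sheaves $\mathcal H^j(M)$ are flat over $A$.

The formation of $D$ commutes with base change because the $Y_a$ are flat. The same holds for $M$ because $D$ is perfect, and for $\mathcal H^j(M)$ by flatness. So after any base change $A\to W(\bar k)$, Proposition 6.2 applies at each closed point of the special fibre of $X$, with some $\theta_j$. Local cohomology injects under the base change $W(k)\to W(\bar k)$. This proves the Du Bois case.

Now let $X_F$ be log canonical, and work locally where it has dimension $n$. There is a finite index one cover $\widetilde X_F\to X_F$. It is log canonical, has trivial canonical sheaf, and its structure sheaf contains $\mathcal O_{X_F}$ as a direct summand. It is Du Bois by [KK].

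Spread out the cover and the splitting. Arrange that $\widetilde X$ and all cohomology sheaves of $\omega^\bullet_{\widetilde X/A}$ are flat over $A$, and that $\mathcal H^{-n}\omega^\bullet_{\widetilde X/A}\cong\mathcal O$. These properties survive base change to $W(k)$.

Let $\widetilde R$ be a local ring of $\widetilde X_{W(k)}$ at a closed point of the special fibre. By local duality, $H^{n+1}_{\mathfrak m}(\widetilde R)$ is the injective hull $\mathsf E$ of the residue field. By the Du Bois case, there is a perfectoid $\widetilde R$-algebra $T$ for which
$$\mathsf E\to\mathsf E\otimes T=H^{n+1}_{\mathfrak m}(T)$$
is injective. This means that $\widetilde R\to T$ is pure. Finally, a local ring of $X_{W(k)}$ maps purely to the product of the finitely many rings $\widetilde R$ over it, and a finite product of perfectoid rings is perfectoid. ∎

## 7. Proof of Theorem C

Let $V=\operatorname{Spec}_Y\bigoplus_{j\ge0}L^j$. The map $V\to\operatorname{Spec}S$ is the blow-up of $S_{\ge j}$ for a suitable $j$. It contracts the zero section $Y$ to the vertex $\operatorname{Spec}W$, and it is a log resolution over $W$. The relative dimension is $n=m+1\le p-2$.

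**Part (2).** Here $\omega_V$ is trivial, so $\mathcal J(\operatorname{Spec}S)=S$. Apply Theorem A.

In the other two cases $H^i(Y,L^j)=0$ for all $i,j>0$. In part (1) this is Kodaira vanishing for the liftable variety $Y_k$ [DI], and in part (3) it holds for degree reasons. So for the diagram $V\leftarrow Y\to\operatorname{Spec}W$ we have
$$S\cong R\lim\big(R\Gamma(V,\mathcal O)\to R\Gamma(Y,\mathcal O)\leftarrow W\big).\tag{10}$$

**Part (1).** We may assume that $k$ is algebraically closed. Apply Proposition 6.2 to the projective cone, with $V$ replaced in the diagram by its compactification $\mathbb P_Y(\mathcal O\oplus L)$. Hypothesis 1 is (10), and hypothesis 2 holds for $\ell\gg0$. Hypothesis 3 holds for a general hypersurface avoiding the vertex, since the cone is smooth elsewhere. So the local ring at the vertex is perfectoid injective. Its canonical module is free, so it is perfectoid pure, as in the proof of Theorem B.

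**Part (3).** For every affinoid perfectoid $(D,D^+)$ over the generic fibre of $S$, the ring $D^+$ is a perfectoid $S$-algebra. This gives a map $S_{\rm perfd}\to\mathcal P(S)$. Choose $c$ with $\frac2{p-1}<v(c)<1$. Proposition 3.1, together with (10) and (1), gives maps
$$\widehat S\to S_{\rm perfd}\to\mathcal P(S)\xrightarrow{\rho}S\widehat\otimes\mathcal O_C\to\widehat S$$
whose composite is the identity. So $\widehat S$ is lim-perfectoid pure.

On the other hand, $S$ is normal and $\mathbb Q$-Gorenstein. Adjunction on $Y\subset V$ shows that this divisor has discrepancy $-3/2$. So the generic fibre is not log canonical at the vertex. By [B2, Theorem C], the local ring of $S$ at $(p,S_{>0})$ is not perfectoid pure, and hence neither is $\widehat S$. ∎
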